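# Erdős's four-in-a-line conjecture and an improved lower bound

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $t_k^{(r)}(n)$ be the largest number of lines containing exactly $k$ points of an $n$-point set in $\mathbb R^2$ with no $r$ collinear points, and put $t_k=t_k^{(k+1)}$. Erdős conjectured that $t_k^{(r)}(n)=o(n^2)$ for all $r>k\ge4$; see [BMP].

Improving on Kárteszi, Grünbaum, Ismailescu, Brass and Elkies, Solymosi and Stojaković [SS] proved that
$$t_k(n)>n^{2-c/\sqrt{\log_2 n}},\qquad c=2\log_2(4k+9),$$
for large $n$. To my knowledge this is the best previous lower bound, and no general upper bound of order below $n^2$ was known. The conjecture was known for sets lying on a curve of bounded degree [ES, RSZ].

We improve both bounds. The main result proves the conjecture.

**Theorem 1.** For all $\delta>0$ and $r$ there is $n_0$ with the following property. If a set of $n\ge n_0$ points in $\mathbb R^2$ has at least $\delta n^2$ lines containing four or more of its points, then it has $r$ collinear points. In particular $t_k^{(r)}(n)=o(n^2)$ for all $r>k\ge4$.

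**Theorem 2.** Fix $k\ge4$. Let $R_k$ be the least $R$ such that $\mathbb Z^2$ contains $k$ pairwise non-parallel vectors of squared length at most $R$. Then
$$t_k(n)\ge n^{2-(c_k+o(1))/\sqrt{\log_2 n}},\qquad c_k=\sqrt{8\log_2R_k}.$$

Since $R_k\le k^2$, we have $c_k\le4\sqrt{\log_2k}<2\log_2(4k+9)$. For $k=4$ the constant drops from about $9.29$ to about $2.83$. Theorem 1 gives no explicit rate.

Besides textbook facts, we use the following results.

* **(T1)** [Tó] Among $N$ points in $\mathbb C^2$, there are $O(N^2/k^3+N/k)$ lines with at least $k\ge2$ points.
* **(T2)** ([El]; over $\mathbb C$, [Mu, PRRW].) Let $S\subset\mathbb C$ with $|S|\le m$. If $\delta m$ non-horizontal, non-vertical lines each contain at least $\delta m$ points of $S\times S$, then $\gg_\delta m$ of them are parallel or concurrent.
* **(T3)** [RSZ, §6] Take $m$ points on each of three irreducible complex plane curves of bounded degree, not necessarily distinct. They form $O(m^{11/6})$ collinear triples of distinct points, one from each set, unless the union of the curves is a line or a cubic.
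* **(T4)** (Balog–Szemerédi–Gowers and Green–Ruzsa; [TV, GR].) Let $B,C$ be subsets of size at most $m$ of an abelian group. If $\delta m^2$ pairs in $B\times C$ have at most $m$ distinct sums, then $\gg_\delta m^2$ of these pairs lie in a product of two translates of a proper coset progression of rank $O_\delta(1)$ and size $O_\delta(m)$.
* **(T5)** [FK] For $M\ge M_0(\delta,N)$, every subset of $[M]^2$ of density $\delta$ contains a homothetic copy of $[N]^2$.

Sections 3–5 show that a counterexample to Theorem 1 has no group structure and cannot degenerate at a valuation of residue characteristic zero. Sections 6–7 pass to a stationary limit, where all valuations can be controlled at once. Section 8 shows that this limit is algebraic, and Section 9 finds a group structure in it.

The use of Chasles's theorem in Section 4 follows [GT, ES]. The localization in Section 6 is in the spirit of [So], and the limit is a Furstenberg correspondence. Section 8 uses a version of the determinant method of Bombieri–Pila and Heath-Brown.

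## 2. Proof of Theorem 2

We use Behrend-type spheres, as in [SS]. Let $R=R_k$ and let $(s_i,t_i)$ be the $k$ vectors. Fix $\varepsilon>0$ and put $N=\lceil\sqrt{2\log_2n/\log_2R}\rceil$. Let $v$ be the volume of the ball of radius $\rho$ in $\mathbb R^N$, where $\rho$ is chosen so that
$$2^{\varepsilon N}R^{N/2}v\rho^{-2}=n.$$
Then $\log_2\rho\sim(\log_2n)/N\asymp N$, and the ball contains $(1+o(1))v$ integer points.

For independent uniform integer points $X,Y$ of the ball, symmetry gives $\mathbb E(X\cdot Y)^2\le\rho^4/N$. Hence $\gg v^2\rho^{-6}$ pairs share one Gram matrix with $|X\cdot Y|\le2\rho^2/\sqrt N$. For these pairs, $s_iX+t_iY$ lies on a fixed sphere of squared radius at most $(1+o(1))R\rho^2$. Let $S_i$ be the set of integer points of that sphere. Fixing $N-2$ coordinates and using the divisor bound for sums of two squares gives
$$|S_i|\le2^{o(N)}R^{N/2}v\rho^{-2}\le n/k.$$

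Take the points $(s_i:t_i:z)\in\mathbb P^{N+1}$ with $z\in S_i$. If the first two coordinates map a line isomorphically to $\mathbb P^1$, the line contains at most one such point for each $i$. Any other line contains points for only one $i$, hence at most two points. Each chosen pair gives its own $k$-point line $\{(s:t:sX+tY)\}$.

Project generically to the plane and add generic points. This gives $t_k(n)\gg n^22^{-2\varepsilon N}R^{-N}\rho^{-2}$, and $\varepsilon$ is arbitrary. ∎

## 3. Bad sequences

A *system* is a set $L$ of quadruples $(a,b,c,d)\in A\times B\times C\times D$, called *lines*, any two of which share at most one entry. The four disjoint *classes* consist of the *points* that occur, and $m$ denotes the number of points. A *realization* over a field $F$ maps the points injectively to $\mathbb P^2(F)$ so that the quadruples lie on pairwise distinct lines. A finite realization in characteristic zero can be transferred to $\mathbb C$.

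Fix $r$. A finite system is *legal* if it has a real realization with no $r$ collinear points. A *bad sequence* is a sequence of legal systems with $m\to\infty$ and $|L|\gg m^2$. If Theorem 1 fails, random four-colouring produces a bad sequence. We show that none exists.

We suppress the index of the sequence. To *refine* is to pass to a subsequence and keep $\gg m^2$ lines. A bad sequence *of subsystems* may be much smaller than a refinement.

A function on lines is *tight* if, for each $\varepsilon>0$, it takes $O_\varepsilon(1)$ values outside a set of $\varepsilon m^2$ lines. Equivalently, no refinement has all fibres of size $o(m^2)$. A tight function is constant on a refinement.

**(F1)** We can refine so that every point lies on $\gg m$ lines, by repeatedly deleting points of small degree.

**(F2)** Suppose $f(\ell)=f_0(p)$ for two points $p$ of each line $\ell$, where $f_0$ is a function on points. Then $f$ is tight. Indeed, if a value is taken on $n_i$ lines and $m_i$ points, then $n_i\le m_i^2$, so
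$$\sum_{n_i\le\varepsilon m^2}n_i\le\sqrt\varepsilon\,m\sum m_i\le\sqrt\varepsilon\,m^2.$$
If only $f(\ell)\asymp f_0(p)>0$, then $f$ is constant up to a bounded factor on a refinement. To see this, round the logarithms and first fix their differences.

**(F3)** Assign to each line $\ell$ a set $\Delta_\ell$ of points containing its point in one fixed class. Suppose that, for each point $p$ of a second fixed class, the sets $\Delta_\ell$ with $p\in\ell$ are nested. Then on a refinement all $\Delta_\ell$ have a common point. Indeed, at most $\varepsilon m$ lines through each $p$ have $|\Delta_\ell|\le\varepsilon m$, and we average over the others.

## 4. Group labellings

A *group labelling* of three classes maps each injectively to an abelian group so that the three labels on every line sum to zero. We require the finite subgroups to be generated by two elements. The group law of a reduced complex cubic, reducible or not, gives such a labelling when each class lies on one component and no line of $L$ is a component.

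**Lemma 3.** If three classes of a bad sequence have a group labelling, then after refining they lie on one irreducible cubic in the legal realization.

*Proof.* Let the classes be $B,C,D$ and put $N=3r+5$. The coset progression in (T4) is a proper progression of bounded rank. Cut it into long blocks of fixed length along its longest side, and apply (T5) to products of two blocks. After fixing the dilation factor, we obtain one step $q$ such that $\gg m^2$ lines $(b,c,d)$ are centres of full grids
$$(b_i,c_j,d_{-i-j}),\qquad |i|,|j|\le3N.$$
Here $b_i=b+iq$, $c_j=c+jq$ and $d_k=d+kq$. The $b_i$ are distinct, as are the $c_j$.

Consider the nine points whose indices differ by at most one from $(i,j,-i-j)$. They are the intersection of two triples of grid lines, given by the even and odd permutations of $(1,0,-1)$. By Chasles's theorem, a cubic through eight of them contains the ninth.

Take a real cubic through $b_{-1},b_0,b_1,b_2,c_{-1},c_0,c_1,d_{-1},d_0$. Apply this rule at $(i,j)=(0,0),(1,0),(0,1),(1,1),\dots$, then at $(1,-1),(0,-1),\dots$, and then along $j=0$. The cubic contains the whole grid with $|i|,|j|\le N$.

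If the cubic were reducible, all but three of these $(2N+1)^2$ lines would have one of their three points on a linear component. There are fewer than $3r$ such points, each on at most $2N+1$ of the lines, which is impossible.

The cubic is therefore irreducible. By Bézout it is determined by the $b_i$, hence by $b$. It is also determined by $c$. Apply (F2). ∎

**Lemma 4.** No bad sequence has complex realizations in which two classes each lie on a line.

*Proof.* Suppose $A$ and $B$ lie on two lines. After (F1), no other points lie on these lines. Identify each, minus their intersection, with $\mathbb C$. Projection from $c\in C$ is an affine map whose graph contains $\gg m$ points of $A\times B$. Parallel or concurrent graphs correspond to collinear centres. So by (T2) we can refine to put $C$ on a line, and likewise $D$.

Both $(A,B,C)$ and $(A,B,D)$ now have group labellings. Apply Lemma 3 twice. The two irreducible cubics share unboundedly many points, so they coincide. This cubic contains four collinear points, a contradiction. ∎

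## 5. Valuations

Valuations are non-archimedean and written multiplicatively, with arbitrary value group in this section. A bar denotes reduction. Logarithms are now natural.

**Lemma 5.** Let $X,Y,Z$ be finitely supported random variables in a torsion-free abelian group, with $X+Y+Z=0$. Let $J$ be the sum of their three pairwise mutual informations. Two independent copies of $(X,Y)$ differ with probability at most $800J$.

*Proof.* We may work in $\mathbb Z^n$ and assume $\sqrt{2J}<\varepsilon\le1/20$. For a character $\chi$, put $s_X=(1-|\mathbb E\chi(X)|)^{1/2}$.

For probability vectors, $\|\sqrt P-\sqrt Q\|_2^2\le\mathrm{KL}(P\|Q)$. Thus, for $|\zeta|=1$, the square root of $\mathbb E(1-\operatorname{Re}\zeta\chi(X+Y))$ changes by at most $\varepsilon$ when $X,Y$ are made independent. Minimizing over $\zeta$ gives
$$s_Z\ge(s_X^2+s_Y^2-s_X^2s_Y^2)^{1/2}-\varepsilon,$$
and the same holds after permuting the variables.

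If the largest of the three numbers were $s_X=10\varepsilon$, we would get $s_Y\ge9\varepsilon$ and then $s_Z\ge(\sqrt{160}-1)\varepsilon>s_X$. The character group is connected, so all three numbers stay below $10\varepsilon$. Parseval gives $\Pr(X\ne X')\le200\varepsilon^2$, and likewise for $Y$. Let $\varepsilon\downarrow\sqrt{2J}$. ∎

**Proposition 6.** Suppose a bad sequence is realized over valued fields of residue characteristic zero, and the projection $x(p)=(p_1:p_2)$ is defined and injective on each line. After extending the fields, there are a bad sequence of subsystems and Möbius changes of $x$ with the following property. The subsystems have complex realizations in which every class with constant $\bar x$ lies on a line.

*Proof.* Take the fields $K$ algebraically closed and nontrivially valued.

**Step 1: normalization.** Make all values $x_p$ finite. Refine so that a closest pair on each line is, say, $a,d$. By (F3), translate so that $|x_a-x_d|=\max(|x_a|,|x_d|)$ on every line. Let $t_1\le t_2\le t_3\le t_4$ be the four values $|x_p|$, and refine to fix their order.

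If $t_2<t_3$, use (F3) to scale so that $t_2\le1<t_3$. If $t_2=t_3$, use (F2) to scale so that $t_2=1$; all distances on a line are then at least $1$. In both cases no three points of a line have the same $\bar x$.

Refine so that equality of $\bar x$ partitions the classes into the same *blocks* on every line. By assigning residues randomly to blocks and refining, we may assume that different blocks use disjoint sets of residues.

**Step 2: balls.** Write $p=(\xi_p,y_p)$ with $\xi_p\in K^2$ of sup norm one. A line is a vector $w\in K^2$ satisfying $y_p=\xi_p\cdot w$ at its points. The *children* of a closed ball are its open sub-balls of the same radius.

For a ball $Q$, let $L_Q$ be its set of lines. For a class $E$, let $E_Q$ consist of the points whose equation has a solution in $Q$. If $p\in E_Q$ and $p'\in E'_Q$ belong to different blocks, their unique common solution lies in $Q$. Hence $\sum|E_Q||E'_Q|\le m^2$ over any disjoint family of balls.

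So all but $O(m^2/M)$ lines in such a family lie in balls with $|E_Q||E'_Q|\le M|L_Q|$ for all such pairs of classes. Each class $E$ has two classes $E',E''$ outside its block, and $|L_Q|\le|E'_Q||E''_Q|$. These balls are therefore *balanced*:
$$|E_Q|\le M|L_Q|^{1/2}\quad\text{for every class }E.$$

**Step 3: a dichotomy.** Call a ball *heavy* if it contains more than $\varepsilon|L|$ lines. Let $Q^+(\ell)$ be the smallest heavy closed ball containing $\ell$.

Choose two lines in different children of each of the at most $1/\varepsilon$ minimal heavy closed balls. Then $Q^+(\ell)$ has centre $w_0$ and radius $\|w_\ell-w_0\|$ for a chosen $w_0$. This radius equals $|y_p-\xi_p\cdot w_0|$ for at least two points of $\ell$. By (F2), $Q^+$ is tight. Consider whether the child of $Q^+(\ell)$ containing $\ell$ is also tight. We find that one of the following holds.

* **(I)** A refinement lies in one closed ball, each child of which has $o(m^2)$ lines.
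* **(II)** For every $\varepsilon>0$, all but $\varepsilon|L|$ lines lie in $O_\varepsilon(1)$ disjoint balls, each with at most $\varepsilon|L|$ lines.

In case (I), normalize the ball to be the unit ball. Points reduce to $\bar p=(\bar\xi_p:\bar y_p)$, and children correspond to reduced lines. *There must be four blocks.* Indeed, if $A,D$ formed a block, then $\bar a=\bar d$ would be constant on a refinement by (F2). Each of $b,c$ would then determine the child, contradicting (F2).

A *jump* is a bad sequence of subsystems satisfying (I) with $O(1)$ lines in each child. **A jump proves the proposition.** Keep one line per child. At most $m^2/M$ of the kept lines contain a point whose reduction has more than $M$ preimages; discard them. Choose a random preimage of each remaining reduced point. On a refinement, reduction is now a realization, and constant $\bar x$ means collinear.

In case (II), the following holds for each class, say $A$:

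$(*)$ There are two disjoint balls and $\gg m$ points $a$, each lying on $\gg m$ lines in both balls.

Indeed, at least half of the lines lie in boundedly many balanced balls. A point lies on at most $M\sqrt{\varepsilon|L|}$ lines in any one of them. Fix $M$, take $\varepsilon$ small, and apply pigeonholing.

**Step 4: if three classes have constant, distinct $\bar x$, there is a jump.** Let them be $A,B,C$. Scale so that the $\bar\xi_p$ are three fixed vectors with sum zero. Let $I(Q)$ be the sum of the pairwise mutual informations of $a,b,c$ for a uniform line of $L_Q$. Its value $I$ for the whole system is at most $3\log(m^2/|L|)=O(1)$.

Normalize a closed ball $Q$ to be the unit ball. Then $\bar y_a+\bar y_b+\bar y_c=0$, and any two of these residues determine the child. The chain rule gives
$$I(a;b)\ge I(\bar y_a;\bar y_b)+I(a;b\mid\bar y_a,\bar y_b).$$
By Lemma 5, $I(Q)$ exceeds its weighted average over the children by at least $(1-\pi)/800$, where $\pi$ is the proportion of $L_Q$ in the largest child.

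The heavy balls for $\varepsilon=1/2$ form a chain. Summing along it shows that the average of $I(Q)$ over their non-heavy children, which partition $L$, is at most $I-1/1600$.

If a refinement lies in such children of bounded size, tightness of $Q^+$ gives a jump. Otherwise, Markov's inequality and Step 2 give balanced children of unbounded size with $I(Q)\le I-1/3200$. These form a bad sequence, and we repeat. Since $I\ge0$, the process ends.

**Step 5: if there are at least three blocks, there is a jump.** Suppose first that every refinement satisfies (II). For $w,w'$ in two fixed disjoint balls, the reduced direction of $w-w'$ is constant. Thus $(*)$ lets us make $\bar x$ constant on each class, and Step 4 applies.

Now suppose (I) holds. Unless we have a jump, refine so that all nonempty children are balanced and their sizes tend to infinity. Put $n_Q=|L_Q|^{1/2}$. The *weight* of a reduced point is its number of preimages. Call it *light for $Q$* if its weight is at most $\eta n_Q$.

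For dyadic $\omega$, let $N_\omega$ count the reduced points of weight in $(\omega/2,\omega]$, so $\sum\omega N_\omega\le2m$. Let $k=k(\omega,Q)$ count those on the reduced line $Q$. The number of lines with a light point is
$$\ll\sum_Q\sum_{\omega\le2\eta n_Q}\omega k\,n_Q.$$

* Terms with $k\le k_0$ contribute $O(k_0\eta m^2)$.
* For $k_0<k\le2\sqrt{N_\omega}$, (T1) gives $\sum_Qk^2\ll N_\omega^2/k_0$. By Cauchy–Schwarz, these terms contribute $O(m^2/\sqrt{k_0})$.
* For $k>2\sqrt{N_\omega}$, inclusion–exclusion gives $\sum_Qk\le2N_\omega$. These terms contribute $O(m\max n_Q)=o(m^2)$.

Choose $k_0$ large and then $\eta$ small. In some child, half of the lines have no light point. These lines use $O(1/\eta)$ reduced points. They form a bad sequence, and Step 4 applies to a refinement of it.

**Step 6: two blocks are impossible.** Let the blocks be $\{A,D\}$ and $\{B,C\}$. Every refinement satisfies (II). By (F2), we can arrange that $\bar x=0$ on the first block and $\bar x=\infty$ on the second. By (F3) and symmetry, we can also arrange
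$$|x_d|\le|x_a|=|x_a-x_d|<1.$$
Write $w=(\alpha,\beta)$, so that $y_p=\alpha+x_p\beta$ on $A\cup D$.

For any choice of $\alpha_0$, the function $|\alpha-\alpha_0|$ is tight. It is constant on each ball from (II) that misses $\{\alpha=\alpha_0\}$. For the remaining balls, the sets $B_Q$ are disjoint, as are the sets $C_Q$. Those balls therefore contain at most $\sum\sqrt{\varepsilon|L||B_Q||C_Q|}\le\sqrt\varepsilon\,m^2$ lines.

Apply $(*)$, and normalize the two balls to lie in the unit ball at distance one. Consider one of the resulting points $a$, and lines $(\alpha,\beta),(\alpha',\beta')$ through it, one in each ball. Then $|\alpha-\alpha'|=|x_a|$. The disc $\{t:|t-y_a|\le|x_a|\}$ contains $\alpha$ and $\alpha'$. It also contains $y_d$ for $\gg m$ points $d$.

By averaging, some $\alpha_0$ lies in the discs of $\gg m$ points $a$. For these points,
$$\max(|\alpha-\alpha_0|,|\alpha'-\alpha_0|)=|x_a|.$$
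Thus $|x_a|=|\alpha-\alpha_0|$ on a refinement, and by tightness we can make $|x_a|$ constant. Rescale $x$ so that $|x_a|=1$. There are now exactly three blocks. Step 5 gives a jump, which requires four blocks by Step 3. This contradiction completes the proof. ∎

We use Proposition 6 with an elementary observation. After any Möbius change, a disc in $\mathbb P^1$ or its complement lies in one residue class. So if a disc separates two classes, one of them has constant $\bar x$.

**Lemma 7.** No bad sequence has a group labelling of three classes. No bad sequence has complex realizations with three classes on curves of bounded degree.

*Proof.* The second assertion follows from the first and (T3). For the first, Lemma 3 lets us assume that $B,C,D$ lie on an irreducible real cubic. Choose affine coordinates with distinct abscissae $x_p$.

Fix a large $t$. Use $O(m/t)$ vertical lines avoiding the points to divide them into bounded slabs of at most $t$ points. These lines and the line at infinity meet the cubic in $O(m/t)$ points. The duals of those points, together with the curve of lines meeting the cubic non-transversally, cut the dual plane into $O((m/t)^2)$ faces. On each face, the slabs containing the intersections with the cubic are constant.

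Group the lines of $L$ by face and by the slabs of $b,c,d$. There are $O((m/t)^2)$ groups, each with at most $t^2$ lines. Each point occurs in $O(m/t)$ groups. Hence half of the lines lie in groups with $\gg t^2$ lines and $O(t)$ points, with constants independent of $t$.

For fixed $M$, only $O_M(m/t)$ pairs of slabs have distance at most $M$ times their smaller width. These pairs account for $O_M(mt)$ lines. So, as $m\to\infty$, we can choose groups as above, of one combinatorial type, in which all three ratios of distance to smaller width tend to infinity.

Take their ultraproduct, with the bounded elements as valuation ring. Any two of $B,C,D$ are now separated by a disc. Letting $t\to\infty$ gives a bad sequence. Proposition 6 puts at least two classes on lines, contradicting Lemma 4. ∎

We now fix a convention. If some bad sequence has complex realizations with a class on a line, name that class $A$. In this case, call a realization *admissible* if its first coordinate $u_0$ vanishes on $A$ and nowhere on $B\cup C$. Otherwise, require only that $u_0$ vanish nowhere on $B\cup C$. In either case, some bad sequence has admissible complex realizations.

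Represent points by vectors. A *section* is a function on these vectors that agrees with a linear form on each line. For a section $u$ and a valuation, put
$$X(u)=\{p\in B\cup C:|u(p)|<|u_0(p)|\}.$$
For the trivial valuation this is the zero set of $u$. A set *splits* a line if it contains exactly one of $b,c$.

**Proposition 8.** For every $\eta>0$ and every $m\ge m_0(\eta)$ there is $p_0$ with the following property. Take a legal system with at most $m$ points, admissibly realized over a valued field of residue characteristic zero or greater than $p_0$. Then every $X(u)$ splits at most $\eta m^2$ lines.

*Proof.* If this fails in residue characteristic zero, the split lines form a bad sequence. Refine so that the disc $|u/u_0|<1$ separates $B$ from $C$. The pair $(u,u_0)$ gives coordinates on each line. Adding a generic linear form in the original coordinates therefore gives a new planar realization.

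Proposition 6 puts $B$ or $C$ on a line. In the second case of our convention, this is a contradiction. In the first case, $u_0=0$ on $A$, so $A$ also lies on a line, contradicting Lemma 4.

For fixed $m$, failures with residue characteristics tending to infinity would have an ultraproduct failing in residue characteristic zero. ∎

## 6. A stationary limit

Let $T(z,\rho)\subset\mathbb Z^2$ be the square with centre $z$ and radius $\rho$, and put $T_R=T(0,R)$.

**Lemma 9.** After refining a bad sequence, we can place its lines at distinct sites of $\{0,\dots,m\}^2$ so that:

* **(G1)** The lines in any square of radius $\rho\ge1$ involve $O(\rho)$ points.
* **(G2)** The displacement $(\Delta_1,\Delta_2)$ between two lines satisfies $|\Delta_1|\ll|\Delta_2|$ if they share $b$, and $|\Delta_2|\ll|\Delta_1|$ if they share $c$.

*Proof.* Use the legal realization with distinct abscissae. Divide the points evenly among a large constant number of vertical strips, and refine so that the classes occupy four disjoint strips. Let $\phi_E(\ell)$ count the points of class $E$ strictly below $\ell$.

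For any two classes, $(\phi_E,\phi_{E'})$ is injective on $L$. Indeed, of two distinct lines, one is strictly above the other throughout at least one of the two strips. We place lines using $(\phi_B,\phi_C)$.

Let $E''$ be a third class. There are signs for $\psi=(\pm\phi_E,\pm\phi_{E'})$ with the following property: if $\psi(\ell')>\psi(\ell)$ in both coordinates, then $\ell'$ is above $\ell$ throughout the strip of $E''$. This holds because the difference of two lines is an affine function.

List the lines on one diagonal of slope one in the $\psi$-grid as $\ell_1,\ell_2,\dots$. The sequence $f_i=\phi_{E''}(\ell_i)$ is nondecreasing; extend it by $0$ on the left and $m$ on the right. By the Hardy–Littlewood inequality, all but $O(m/M)$ indices satisfy
$$f_{i+\rho}-f_{i-\rho}\le M\rho\quad\text{for all integers }\rho\ge1.$$
Any line within $\psi$-distance less than $\rho$ of $\ell_i$ lies between $\ell_{i-\rho}$ and $\ell_{i+\rho}$ over $E''$, where a missing line imposes no condition. For a good index, all such lines therefore involve at most $M\rho$ points of $E''$, and their values of $\phi_{E''}$ differ by at most $M\rho$.

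Discard the bad indices on all diagonals, for all triples of classes. This costs $O(m^2/M)$ lines. Using $(B,C)$ to control $A,D$, and then $(A,D)$ to control $B,C$, proves (G1).

Along the lines through $b$, ordered by slope, $\phi_C$ and $\phi_D$ are strictly monotone. The same maximal inequality gives $|\Delta\phi_D|\le M|\Delta\phi_C|$ after discarding another $O(m^2/M)$ lines. The pair $(C,D)$ then controls $\phi_B$. The argument for $c$ is symmetric. ∎

Apply Lemma 9 to a bad sequence with admissible realizations, and move a uniformly random site to the origin. Record which sites are occupied and which points coincide. Also record which rational polynomials in the coordinates of the points, indexed by site and class, vanish.

These data lie in a countable product of two-point spaces. Take a weak limit of their laws, and an ergodic component in which lines have positive density. The vanishing polynomials form a prime ideal.

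We obtain a stationary ergodic random system $L\subset\mathbb Z^2$ satisfying (G1) and (G2). It has an admissible realization over a countable field $F$ of characteristic zero, which we embed in $\mathbb C$. All its finite subsystems are legal. We can arrange two further properties.

* **(G3)** For a constant $\varepsilon_0>0$, every line $\ell$ has the following property for all large $\rho$: each of its points $b,c$ lies on at least $\varepsilon_0\rho$ lines in $T(\ell,\rho)$.
* **(G4)** The graph with edges $bc$ is connected.

To obtain (G3), condition on $0\in L$. Tiling and (G1) show that $b$ lies on at most $\varepsilon\rho$ lines of $T_\rho$ with probability $O(\varepsilon)$, uniformly in $\rho$. So $b$ lies on infinitely many lines. Their second coordinates are distinct by (G2), and by stationarity there is no first or last one. Shifting to the next such line preserves the conditioned law. By Birkhoff's theorem these coordinates have a density, which is positive by the preceding estimate. The same holds for $c$, using first coordinates.

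Keep the lines for which both densities exceed a small constant, chosen so that at least half of the mass remains. Repeatedly delete every $b$ or $c$ that retains less than $1/8$ of its lines in asymptotic frequency. The total mass lost is at most $1/4$. By (G2), the remaining system satisfies (G3).

Call a line *$\rho_0$-slow* if the bound in (G3) fails for some $\rho\ge\rho_0$. Through each $b$, the frequency of slow lines tends to zero as $\rho_0\to\infty$. Following the points $c$ of the other lines shows that every connected component has lower density $\gg\varepsilon_0^2$. There are thus finitely many components. Choose one uniformly and again pass to an ergodic component. This gives (G4).

From now on, statements hold almost surely. A construction is *equivariant* if it is measurable and commutes with translations. A nonempty equivariant set of sites has positive density. All remaining valuations are real-valued. Events asserting the existence of a section or valuation over $F$ are analytic, and hence measurable.

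## 7. A zero–one law

**Lemma 10.** There are $\theta\in(0,1/4)$ and $N$ such that the following holds for all large $\rho_0$. Declare an equivariant set of sites of density at most $\theta$ to be *exceptional*. Call $X\subset B\cup C$ *smooth* if it splits at most $\theta\rho_0^2$ lines of $T(z,\rho_0)$ for each non-exceptional $z$.

One can equivariantly assign, to a set of sites $z$ of density at least $1/2$, nonempty *pieces* $W_z\subset B\cup C$ of points occurring in $T(z,\rho_0)$, so that:

1. A smooth set contains at most $1\%$ or at least $99\%$ of each piece. In the latter case we call it *large* on the piece.
2. The pieces fall into at most $N$ families, and a smooth set is large on all or none of the pieces in each family.

*Proof.* We choose $N$ first, then $\theta$, then $\rho_0$. Implied constants are independent of all three. For large $\rho_0$, slow lines have density at most $\theta$.

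By the maximal and pointwise ergodic theorems, at least half of the sites $z$ have two properties. First, $T(z,\rho_0)$ contains $\gg\rho_0^2$ lines. Second, every $T(z,\rho)$ with $\rho\ge1$ contains at most $\sqrt\theta\,\rho^2$ exceptional sites and slow lines. Fix such a $z$.

Let $Y$ be an intersection of at most $N$ smooth sets. Averaging over squares of radius $\rho_0$ shows that $Y$ splits $O(N\sqrt\theta\,\rho^2)$ lines of $T(z,\rho)$, for every $\rho\ge\rho_0$.

Let $f(W)$ count the lines of $T(z,\rho_0)$ with $b,c\in W$. Choose $W_z$ to maximize $f(W)/|W|^{3/2}$, breaking ties equivariantly. By (G1), the maximum is $\gg\sqrt{\rho_0}$. Since $f(W)\le|W|^2$, we get $f(W_z)\gg\rho_0^2$.

If $Y$ contains a proportion $\alpha$ of $W_z$, maximality shows that it splits at least
$$\bigl(1-\alpha^{3/2}-(1-\alpha)^{3/2}\bigr)f(W_z)$$
lines. For small $\theta$ this proves assertion 1, also for the intersections $Y$. By induction, an intersection of at most $N$ large smooth sets is large.

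Suppose $Y$ is large on $W_z$. Let $n(\rho)$ count the lines of $T(z,\rho)$ with $b,c\in Y$. Then $n(\rho_0)\ge\kappa\rho_0^2$ for a constant $0<\kappa\le\varepsilon_0^2/100$ independent of $N$.

If $n(\rho)\ge\kappa\rho^2$, at least half of these lines are not slow. They use at least $\rho\sqrt{\kappa/2}$ points of one of $B,C$. Consequently
$$n(2\rho)\ge\bigl(\varepsilon_0\sqrt{\kappa/2}-O(N\sqrt\theta)\bigr)\rho^2\ge\kappa(2\rho)^2.$$
So the lines with $b,c\in Y$ have lower density $\gg\kappa$.

Suppose smooth sets pairwise distinguished $N+1$ pieces. Intersecting these sets and their complements would give $N+1$ disjoint sets $Y$, each large on some piece. This is impossible if $N$ is large in terms of $\kappa$. ∎

Let $V$ be the space of $F$-valued sections of the infinite system. Let $\mathcal X$ consist of the sets $X(u)$, for $u\in V$ and valuations of $F$ of residue characteristic zero. By Proposition 8 and (G1), these sets are smooth once $\rho_0$ is large. They also split $o(R^2)$ lines of $T_R$, uniformly.

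**Lemma 11.** For each $X\in\mathcal X$, either $X$ or its complement is large on every piece and contains $b,c$ for all but $o(R^2)$ lines of $T_R$. This estimate is uniform in $X$. A nonzero section vanishes on at most $1\%$ of each piece, so $e=\dim V$ is finite.

*Proof.* By Lemma 10, finitely many members of $\mathcal X$ distinguish all pairs of pieces that $\mathcal X$ distinguishes. If such a pair exists, (G4) places it in a finite connected subsystem. By ergodicity, such subsystems of some bounded diameter occur with positive density. Each contains a line split by one of the finitely many sets. But those lines have density zero. Thus no pair is distinguished.

As $s\to\infty$, all but a vanishing density of lines lie in a connected subsystem of diameter at most $s$ containing a whole piece. For fixed $s$, only $o(R^2)$ lines of $T_R$ are within distance $s$ of a split line. This proves the first assertion and its uniformity.

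It follows that the sections with large zero set form a subspace $V_0$. For each $R$, a generic member of $V_0$ has exactly the common zeros of $V_0$ in $T_R$. So the equivariant set of lines on which $V_0$ does not vanish has density zero. It is therefore empty, and $V_0=0$. ∎

Extend the three coordinate functions to a basis of $V$. This lifts the configuration to $\mathbb P^{e-1}(F)$, with $e\ge3$, and makes every section a linear form.

## 8. The limit is algebraic

**Proposition 12.** The vectors can be rescaled so that the relation among any three points of a line has algebraic coefficients. Hence, in a suitable basis, all points lie in $\mathbb P^{e-1}(\overline{\mathbb Q})$.

*Proof.* Call a subsystem *algebraic* if it has such a rescaling. A connected system has a *greedy scaling*, defined as follows. Order the points so that each new point $q$ shares a line with an earlier point $p$. Scale $q$ so that $p+q$ is proportional to a third point of that line. If any algebraic rescaling exists, the greedy scaling is one. It therefore suffices to prove that every finite connected subsystem is algebraic.

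Suppose $U$ is not. Enlarge it to contain a piece $W$. The space $V$ is dual to the free vector space on the points modulo the line relations. The relations among the points of $W$ in this quotient follow from finitely many lines. We can thus enlarge $U$ further so that every section of $U$ agrees on $W$ with a member of $V$. By ergodicity, such subsystems $U$ of some bounded diameter occur with positive density.

**Heights.** For large $R$, let $F_R$ be the field generated by the coordinates of the points in $T_R$. It is transcendental over $\mathbb Q$, because $T_R$ contains such a $U$. The prime divisors of a normal projective model, weighted by degree, give discrete valuations $v$ satisfying the product formula. They have residue characteristic zero, and an element that is a unit at all of them is algebraic. Extend each $v$ to $F$. Implied constants below do not depend on $R$.

For a linear form $u$ over $F_R$, apply Lemma 11 to its scalar multiples. It shows that $|u(p)/u_0(p)|_v$ takes one value on at least $98\%$ of every piece. Call this value $\|u\|_v$.

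This defines an ultrametric norm with values in $|F_R|_v$. Any $98\%$ of a piece spans, so the norm is equivalent to the coordinate sup norm, and equal to it for all but finitely many $v$. It is therefore a sup norm in some basis. Give vectors and tensors the induced norms, viewing wedge products as alternating tensors.

The residue field is infinite, so one form of norm one attains $\|p\|_v$ at every point of $T_R$. Comparing with this form gives, uniformly in $v$ and $u$:

$(\dagger)$ If $\|u\|_v=1$, then $|u(p)|_v=\|p\|_v$ on at least $96\%$ of each piece in $T_R$, and for $p=b,c$ on all but $o(R^2)$ lines of $T_R$.

Define $\lambda$ by $e\lambda=\sum_v\log\|p_1\wedge\dots\wedge p_e\|_v$ for any basis of $F_R^e$. For a nonzero tensor $\omega$ of order $j$, put
$$h(\omega)=\sum_v\log\|\omega\|_v-j\lambda.$$
This is unchanged by scaling. For distinct points put
$$g_v(p,q)=\log\frac{\|p\|_v\|q\|_v}{\|p\wedge q\|_v}\ge0,\qquad g(p,q)=\sum_vg_v(p,q).$$
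Thus $g(p,q)=h(p)+h(q)-h(p\wedge q)$, and $g_v(p,q)>0$ exactly when $p,q$ have the same reduction at $v$. Let $g_v(\ell)$ and $g(\ell)$ be the sums over the six pairs on $\ell$.

**Claim A.** For one of our subsystems $U\subset T_R$, put $G=\sum_{\ell\in U}g(\ell)$. Then $|h(p)|\ll G$ for all its points. If $G=0$, then $U$ is algebraic.

Put $G_v=\sum_{\ell\in U}g_v(\ell)$. Wedging a relation $\alpha p+\beta q+\gamma q'=0$ with $q'$ gives
$$\left|\log\frac{|\alpha|_v\|p\|_v}{|\beta|_v\|q\|_v}\right|\le G_v.$$
In the greedy scaling, all the numbers $\log\|p\|_v$ therefore differ by $O(G_v)$. Every ratio of coefficients in a relation then has logarithmic absolute value $O(G_v)$. This proves the second assertion.

By Cramer's rule, the sections of $U$ have a basis with entries of Weil height $O(G)$. So the Plücker vector of $V|_W$ has projective height $O(G)$. By the definition of $\lambda$, this height is
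$$\sum_v\max_{p_1,\dots,p_e\in W}\log\|p_1\wedge\dots\wedge p_e\|_v-e\lambda.$$
By $(\dagger)$, the reductions of $W$ span. The maximum at $v$ is therefore $e\log\|p\|_v+O(G_v)$ for any point $p$ of $U$. Summing proves the claim.

**Claim B.** For fixed $\varepsilon>0$, all but $o(R^2)$ lines of $T_R$ satisfy $g(\ell)\le\varepsilon\max_{p\in\ell}|h(p)|$.

Choose a basis $b_1,\dots,b_e$ among the points of $B$ in $T_R$, minimizing $h_0=\max|h(b_i)|$. The points of $B$ with $|h|<h_0$ lie in a hyperplane. So $h_0\le|h(b)|$ on all but $o(R^2)$ lines.

Cramer's rule gives $\sum_v\log\|b_i^*\|_v\le eh_0-\lambda$ for the dual basis. Apply the product formula to a nonzero coordinate of a tensor $\omega$ of order $j$. This gives
$$h(\omega)\ge-jeh_0.\tag{1}$$
Put $h^+(p)=\max(h_0,h(p))$ and $H(\ell)=\max_{p\in\ell}h^+(p)$. Then $g(p,q)\ll\max(h^+(p),h^+(q))$. If the claim fails, the lines with $g(\ell)>\varepsilon H(\ell)$ give a bad sequence, on which $H(\ell)>0$. We make three reductions.

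*Comparable heights.* Write $h(\ell)=h(p\wedge q)$ for distinct $p,q\in\ell$. For two lines $\ell,\ell'$ through $p$, the inequality $\|p\|\,\|p\wedge q\wedge q'\|\le\|p\wedge q\|\,\|p\wedge q'\|$ and (1) give
$$h(p)\le h(\ell)+h(\ell')+3eh_0.$$
Discard a line of least height through each point. Every remaining line satisfies $h(p)\le2h(\ell)+3eh_0$ at each of its points. Also, $h(\ell)$ is at most the sum of the heights of any two of its points. Hence three of its points have $h^+\asymp H(\ell)$. By (F2), refine so that $H(\ell)\asymp H$ for one $H=H_R>0$.

*Avoiding curves.* Whenever a refinement puts a further class on a curve of bounded degree in the planar realization, take it. By Lemma 7, two classes remain for which this is impossible. Apply (F1). Every curve of fixed degree now contains $o(m)$ points of these two classes.

*Small residue classes.* Uniformly in $v$, only $o(m)$ points have any given reduction. For $B,C$ this follows from $(\dagger)$. If $\bar a$ were constant on a refinement, then $\bar b$ and $\bar c$ would almost always span the same line with it. By (F2), one line would contain $\bar b$ for $\gg m^2$ quadruples, contradicting $(\dagger)$. The same argument applies to $D$.

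Fix a large integer $\nu$ and put $s=\lfloor\nu^2/4\rfloor$. Sample $p_1,\dots,p_s$ from one of the two curve-avoiding classes and $q_1,\dots,q_s$ from any other class, uniformly and independently. Any $2s$ planar points lie on a curve of degree $\nu$. So, with probability $1-o(1)$, the tensors $p_i^{\otimes\nu}$ are independent modulo the span of the $q_j^{\otimes\nu}$.

In that event, let $\omega\ne0$ be the wedge of all the $p_i^{\otimes\nu}$ with a basis of that span chosen from the $q_j^{\otimes\nu}$. At $v$, we may subtract from each $p_i^{\otimes\nu}$ a multiple of the nearest $q_j^{\otimes\nu}$ without changing $\omega$. This lowers its logarithmic norm by at least $\max_jg_v(p_i,q_j)$. Comparing with (1) gives
$$\sum_i\sum_v\max_jg_v(p_i,q_j)\ll s\nu H.$$
Outside that event, the left side is $O(s^2H)$.

Because residue classes are small, inclusion–exclusion at each threshold gives, uniformly in $v$,
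$$\mathbb E\max_jg_v(p_1,q_j)\ge(1-o(1))\,s\,\mathbb Eg_v(p_1,q_1).$$
Hence $\mathbb Eg(p_1,q_1)\le(O(1/\nu)+o(1))H$. As $\nu$ is arbitrary, this expectation is $o(H)$.

Since $|L|\gg m^2$, five of the six pairs on a random line have expected $g$ equal to $o(H)$. So does the sixth, because
$$g(a,b)+g(c,d)=g(a,c)+g(b,d)=g(a,d)+g(b,c).$$
This contradicts $g(\ell)\gg H$ and proves Claim B.

Our subsystems $U$ have bounded diameter and positive density. For any $\varepsilon$ and large $R$, one of them consists entirely of lines satisfying Claim B. Claim A gives $G\ll\varepsilon G$. For small $\varepsilon$ we get $G=0$, so $U$ is algebraic, a contradiction. ∎

## 9. Proof of Theorem 1

Use the algebraic coordinates from Proposition 12. Choose $\rho_0$ large enough for Lemmas 10 and 11, and so that Proposition 8 bounds the number of split lines in each square of radius $\rho_0$ by $\theta\rho_0^2/e$. Let $p_0$ be the corresponding bound on the residue characteristic.

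The configurations in these squares fall into countably many types under projective equivalence and Galois conjugation. Keep finitely many types of total probability at least $1-\theta$, and declare the other sites exceptional. There is a number field $K$ such that each non-exceptional square is a projective image of one of finitely many $K$-rational configurations.

Apply Lemma 10 and pigeonholing. We obtain a $K$-rational configuration $Z$, a subset $W\subset Z$, and a set of squares of positive upper density. These squares have the form $\gamma Z$ with $\gamma\in\mathrm{PGL}_e(\overline{\mathbb Q})$, and their pieces $\gamma W$ belong to one family. Choose coordinates so that one of them has $\gamma=1$. By Lemma 11, a hyperplane contains at most $1\%$ of any piece.

**Every such $\gamma$ is defined over $K$.** Let $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/K)$. On each non-exceptional square, $\sigma$ acts as a projective map. Its fixed points there form a union of at most $e$ zero sets of linear forms. So the set of $\sigma$-fixed points of $B\cup C$ is smooth.

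This set contains $W$, hence at least $99\%$ of $\gamma W$. The fixed points of a non-identity projective map lie in two hyperplanes. Therefore $\sigma(\gamma)\gamma^{-1}=1$, and $\gamma\in\mathrm{PGL}_e(K)$.

**Only finitely many places matter.** Choose vectors for $Z$. Let $S$ be a finite set of places of $K$ containing the archimedean places and those of residue characteristic at most $p_0$. Enlarge it so that the $S$-integers form a principal ideal domain and all nonzero minors of the vectors of $Z$ are $S$-units.

Take $v\notin S$ and extend it to $\mathbb C$. Use the coordinate sup norm. Reduction preserves all linear dependences and independences in $Z$, so every linear form $u$ over $K$ satisfies $|u(p)|_v=\|u\|_v$ on at least $99\%$ of $W$.

The sets $X(tu)$, for $t\in\mathbb C^*$, are smooth. Thus $|u/u_0|_v$ takes the same value on at least $98\%$ of $W$ and of $\gamma W$. For nonzero forms $u,u'$ it follows that
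$$\frac{\|u\circ\gamma\|_v}{\|u'\circ\gamma\|_v}=\frac{\|u\|_v}{\|u'\|_v}.$$
So $\gamma$ is a scalar multiple of an isometry. In particular, distinct points of $\gamma Z$ have distinct reductions at $v$.

The lines of the chosen squares inside $T_R$, for suitable $R\to\infty$, form a bad sequence with finitely many cross-ratios. Represent its points by primitive vectors over the $S$-integers. On each line,
$$d=\beta b+\beta'c,$$
where $\beta,\beta'$ are $S$-units, because the three reductions are distinct outside $S$.

**The coefficients can be made constant.** Fix $v\in S$. Choose a $K$-linear map $\xi$ to $K^2$ whose ratio $x$ is finite and injective on the points. Let $t_\ell$ be the least $v$-distance between the four values of $x$ on $\ell$. Since the cross-ratios are bounded, a third value is within $O(t_\ell)$ of a closest pair.

By (F3), refine and translate so that these three values are $O(t_\ell)$. At least two of them have absolute value at least $t_\ell/2$. By (F2), refine and scale so that $t_\ell\asymp1$. The four values now have mutual chordal distances $\gg1$.

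Put $N_v(p)=\|\xi(p)\|_v$ in these coordinates. Then $|\xi(p)\wedge\xi(q)|_v\asymp N_v(p)N_v(q)$ for distinct points on a line, and therefore
$$|\beta|_v\asymp N_v(d)/N_v(b),\qquad |\beta'|_v\asymp N_v(d)/N_v(c).$$

Do this for every $v\in S$. By Dirichlet's $S$-unit theorem, we can multiply each vector by an $S$-unit so that $N_v(p)\asymp1$ at all but one fixed place of $S$. The product formula then bounds $\beta,\beta'$ at every place, so they take boundedly many values.

Refine to make them constant. The maps $b\mapsto\beta b$, $c\mapsto\beta'c$ and $d\mapsto-d$ are a group labelling in $K^e$. This contradicts Lemma 7. No bad sequence exists, and Theorem 1 follows. ∎

## References

[BMP] P. Brass, W. Moser, J. Pach, *Research Problems in Discrete Geometry*, Springer, 2005.

[El] G. Elekes, On linear combinatorics I, *Combinatorica* 17 (1997).

[ES] G. Elekes, E. Szabó, On triple lines and cubic curves: the orchard problem revisited, arXiv:1302.5777.

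[FK] H. Furstenberg, Y. Katznelson, An ergodic Szemerédi theorem for commuting transformations, *J. Analyse Math.* 34 (1978).

[GR] B. Green, I. Ruzsa, Freiman's theorem in an arbitrary abelian group, *J. London Math. Soc.* 75 (2007).

[GT] B. Green, T. Tao, On sets defining few ordinary lines, *Discrete Comput. Geom.* 50 (2013).

[Mu] B. Murphy, Upper and lower bounds for rich lines in grids, *Amer. J. Math.* 143 (2021).

[PRRW] G. Petridis, O. Roche-Newton, M. Rudnev, A. Warren, An energy bound in the affine group, arXiv:1911.03401.

[RSZ] O. Raz, M. Sharir, F. de Zeeuw, Polynomials vanishing on Cartesian products: the Elekes–Szabó theorem revisited, *Duke Math. J.* 165 (2016).

[So] J. Solymosi, Dense arrangements are locally very dense I, *SIAM J. Discrete Math.* 20 (2006).

[SS] J. Solymosi, M. Stojaković, Many collinear $k$-tuples with no $k+1$ collinear points, arXiv:1107.0327.

[Tó] C. Tóth, The Szemerédi–Trotter theorem in the complex plane, *Combinatorica* 35 (2015).

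[TV] T. Tao, V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
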